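\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The optimal dependence on $\eps$ in Dvoretzky's theorem for $\ell_p^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $1\leq p<\infty$ be different from an even integer. We prove that if $\ell_2^k$ embeds
linearly into $\ell_p^n$ with distortion $1+\eps$, and $k^{-a}\leq\eps<1$, then
\[ n\geq c(p,a)\,\frac{k}{\eps^2}. \]
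For $1\leq p<2$ this matches the estimate given by random subspaces. In particular, the
largest $(1+\eps)$-Euclidean subspace of $\ell_1^n$ has dimension of order $\eps^2n$ whenever
$\eps^2n$ exceeds a fixed positive power of $n$. For all $n$ and $\eps$, and every such $p$,
we show that the corresponding dimension for $\ell_p^n$ is
$1+\min\{\eps^2n,(\eps n)^{2/p}\}$, up to a power of $\log(e/\eps)$ and constants depending on
$p$. Thus, apart from this factor, the estimate of Paouris and Valettas for subspaces of $L_p$
cannot be improved by any choice of the section.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This paper is concerned with the size of the largest almost Euclidean subspace of $\ell_p^n$.
For a finite-dimensional real normed space $X$ and $\eps\in(0,1)$, let $k(X,\eps)$ be the
largest $k$ for which $\ell_2^k$ $(1+\eps)$-embeds into $X$, meaning that some linear map
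$U:\ell_2^k\to X$ satisfies $\|x\|_2\leq\|Ux\|_X\leq(1+\eps)\|x\|_2$ for all $x$. Dvoretzky's
theorem \cite{Dvo} says that $k(X,\eps)$ tends to infinity with $n=\dim X$, and V. Milman
\cite{Mil} showed that $k(X,\eps)\geq c(\eps)\log n$. The function $c(\eps)$ was improved in
\cite{Go,Sch1,Sch2,PV2}. Recently Klartag and Moshe \cite{KM} obtained
$k(X,\eps)\geq c\log n/\log(e/\eps)$, which is the behavior of the cube.

The spaces $\ell_p^n$, $1\leq p<\infty$, have much larger Euclidean subspaces, and so do all
$n$-dimensional subspaces $X$ of $L_p$. Figiel, Lindenstrauss and V. Milman \cite{FLM} found
the right order in $n$ for fixed $\eps$. With the refinement of Gordon \cite{Go} (see also
\cite{Sch1}), their result gives $k(X,\eps)\geq c\eps^2n$ for $1\leq p<2$ and
$k(X,\eps)\geq c_p\eps^2n^{2/p}$ for $p>2$. Paouris and Valettas \cite[Theorem 1.1]{PV}
improved the second estimate. Altogether, for every $1\leq p<\infty$ and every
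$n$-dimensional subspace $X$ of $L_p$,
\begin{align}\label{eq:known}
k(X,\eps)\geq c_p\,\psi(n,p,\eps),\qquad \psi(n,p,\eps):=\min\{\eps^2n,(\eps n)^{2/p}\}.
\end{align}
If $N(k,p,\eps)$ denotes the least $n$ such that $\ell_2^k$ $(1+\eps)$-embeds into $\ell_p^n$,
then \eqref{eq:known} gives
\begin{align}\label{eq:known-N}
N(k,p,\eps)\leq C_p\left(\frac{k}{\eps^2}+\frac{k^{p/2}}{\eps}\right).
\end{align}

These estimates come from random subspaces, and their sharpness for \emph{typical} subspaces
of $\ell_p^n$ has been studied by Paouris, Valettas and Zinn \cite{PVZ} and by Pellegrino and
Teixeira \cite{PT}. Such results leave open whether a carefully chosen subspace can do better.
Sometimes it can. This happens for the cube, and also for even $p$, where $\ell_2^k$ embeds
isometrically into $\ell_p^n$ for $n$ large enough (see \cite{Ko} and \cite{Sch3}). For $p=1$
the problem is to find how many segments are needed for their Minkowski sum to approximate the
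Euclidean ball within $1+\eps$, which is the question that opens the paper \cite{BLM} of
Bourgain, Lindenstrauss and V. Milman.

Let us recall what is known in the negative direction. For $p>2$ one has
$N(k,p,\eps)\geq c_pk^{p/2}$, see \cite{BDGJN}. It is proved in \cite{BLM} that
$N(k,1,\eps)\geq c(k)\eps^{-2(k-1)/(k+2)}$, which addresses the case of fixed $k$. An example
of Figiel, presented in \cite{Sch4}, shows that the factor $\eps^2$ is needed for almost
spherical sections of general norms, but the norm in that example is tailored to $n$ and
$\eps$. The closest result to ours is due to Li \cite{Li2}, following Li, Wang and Woodruff
\cite{LWW}. For $p$ not even and $k\geq C_p\log(1/\eps)$, he shows that \emph{some}
$k$-dimensional subspace of $L_p$ needs $n\geq k\eps^{-2}/\mathrm{polylog}(k/\eps)$ in order to
$(1+\eps)$-embed into $\ell_p^n$. His proof counts the members of a large family of subspaces,
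so it gives no bound for a prescribed space such as $\ell_2^k$. Our main result is the
following.

\begin{theorem}\label{thm:main-1}
Let $1\leq p<\infty$, $p\notin2\mathbb N$, and let $a>0$. There exists $c(p,a)>0$ such that for
all $k\geq2$ and all $k^{-a}\leq\eps<1$,
\[ N(k,p,\eps)\geq c(p,a)\,\frac{k}{\eps^2}. \]
Consequently, for every $\delta>0$ we have $k(\ell_p^n,\eps)\leq C(p,\delta)\,\eps^2n$ whenever
$\eps\in(0,1)$ and $\eps^2n\geq n^\delta$.
\end{theorem}

In view of \eqref{eq:known-N}, this determines the order of $N(k,p,\eps)$ for $1\leq p<2$ in
every polynomial range of $\eps$. For instance, there are absolute constants $c,C>0$ such that
\[ c\,\eps^2n\leq k(\ell_1^n,\eps)\leq C\eps^2n,\qquad n^{-0.49}\leq\eps<1. \]
For $p>2$ it determines the order when $k^{-a}\leq\eps\leq k^{1-p/2}$, that is, when the first
term in \eqref{eq:known-N} is the larger one. Our second result has no restriction on the
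parameters and shows that both levels of $\psi$ are present.

\begin{theorem}\label{thm:main-2}
Let $1\leq p<\infty$, $p\notin2\mathbb N$. For all $n\geq1$ and all $\eps\in(0,1)$,
\[ c_p\big(1+\psi(n,p,\eps)\big)\leq k(\ell_p^n,\eps)\leq
C_p\big(1+\psi(n,p,\eps)\big)\log^{p+7}(e/\eps). \]
\end{theorem}

The left-hand inequality is \eqref{eq:known}. Since it holds for all subspaces of $L_p$, the
same two-sided estimate is valid for the minimum of $k(X,\eps)$ over the $n$-dimensional
subspaces $X$ of $L_p$. The logarithmic factor does not involve the dimension. We do not know
whether it can be removed from the level $(\eps n)^{2/p}$.

Let us describe the proof of Theorem \ref{thm:main-1}. An embedding produces a probability
measure $\mu$ on $S^{k-1}$ with at most $n$ atoms, whose one-dimensional marginals have nearly
the same $p$th moments as those of the uniform measure $\sigma$. Averaging the square of the
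error over all directions, in the spirit of \cite{BLM}, shows that the moment tensor
$\int u^{\otimes2r}\,d(\mu-\sigma)$ has Hilbert--Schmidt norm $O(\eps)$. This leads only to
$n\geq c\eps^{-2}$. We prove that the same tensor, viewed as a $k\times k^{2r-1}$ matrix, has
\emph{nuclear} norm $O(\eps)$, and this gains the missing factor $k$. To do so, we test the
embedding on Gaussian vectors and differentiate with respect to their covariance. Passing from
a function to its derivative usually costs a power of $\log(1/\eps)$. Here it costs only a
constant, because quadratic forms are concentrated on the sphere and, when $p$ is not even, a
positivity argument transfers this concentration to $\mu$. The proof is completed by a
dimension count in $(\R^k)^{\otimes r}$.

Section 2 contains the notation and the reduction to measures on the sphere. In Section 3 we
prove the estimate for the moment tensors and deduce a lower bound for the size of the support.
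Theorems \ref{thm:main-1} and \ref{thm:main-2} are proved in Section 4. Section 5 discusses the
hypotheses and gives applications to zonotopes, complex spaces and spherical caps.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background and auxiliary results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We denote by $\sigma$ the uniform probability measure on $S^{k-1}$, by $Z$ a standard Gaussian
vector in $\R^k$ and by $g$ a standard Gaussian variable. The letter $u$ is reserved for points
of $S^{k-1}$. The space $(\R^k)^{\otimes d}$ of tensors of order $d$ carries its usual inner
product, with norm $\|\cdot\|_{\HS}$. We identify tensors with multilinear forms, so that
$T(v,\cdot)$ and $T(v,w,\cdot)$ are the tensors obtained by fixing the first one or two
arguments of $T$. We write $a\lesssim b$ for $a\leq Cb$; the parameters on which $C$ may depend
are shown as subscripts or specified in the text.

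Given $1\leq p<\infty$, put
\[ \Lambda(x):=\big(1+\|x\|_2^2/k\big)^{p/2},\qquad x\in\R^k. \]
If $Q$ is positive semidefinite, then $\E\ip{QZ}{Z}^j\leq(\tr Q)^j\,\E g^{2j}$ for all integers
$j\geq1$, by convexity. Since $\Lambda(x+y)\lesssim_p\Lambda(x)\Lambda(y)$, it follows that
\begin{align}\label{eq:Lambda}
\big(\E\Lambda(y+Q^{1/2}Z)^2\big)^{1/2}\lesssim_p\Lambda(y)\,(1+\tr Q/k)^{p/2}.
\end{align}

\subsection{Gaussian polynomials}

We use two standard facts, for which we refer to \cite{Ja}. The first is a consequence of
hypercontractivity: if $X$ is a polynomial of degree at most $d$ in $Z$, then
\begin{align}\label{eq:hyper}
\|X\|_{L_q}\lesssim_{d,q}\|X\|_{L_1},\qquad 1\leq q<\infty.
\end{align}
The second concerns the Hermite tensors
$H_d(x):=(-1)^de^{\|x\|_2^2/2}\nabla^de^{-\|x\|_2^2/2}$. For every tensor $S$ of order $d$ and
every smooth function $f$ which is bounded together with each of its derivatives,
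\begin{align}\label{eq:hermite}
\E\ip{S}{H_d(Z)}^2\leq d!\,\|S\|_{\HS}^2,\qquad \E f(Z)H_d(Z)=\E\nabla^df(Z).
\end{align}
By the Cauchy--Schwarz inequality these relations imply
\begin{align}\label{eq:bessel}
\|\E\nabla^df(Z)\|_{\HS}^2\leq d!\,\E f(Z)^2.
\end{align}

\subsection{Moments on the sphere}

For $v\in\R^k$ and an integer $r\geq1$ we have
\begin{align}\label{eq:sphere}
\int\ip{v}{u}^{2r}\,d\sigma(u)=\frac{1\cdot3\cdots(2r-1)}{k(k+2)\cdots(k+2r-2)}\,\|v\|_2^{2r}
\leq\left(\frac{r\|v\|_2^2}{k}\right)^r.
\end{align}
With a symmetric $k\times k$ matrix $A$ we associate the centered quadratic form
\[ q_A(u):=\ip{Au}{u}-\frac{\tr A}{k}. \]
For every even integer $m\geq2$,
\begin{align}\label{eq:quad}
\int q_A^m\,d\sigma\lesssim_m\big(\|A\|_{\HS}/k\big)^m.
\end{align}
Indeed, let $X=\ip{A_0Z}{Z}$, where $A_0=A-(\tr A/k)I$. Then
$\E X^2=2\|A_0\|_{\HS}^2\leq2\|A\|_{\HS}^2$, while
$\E X^m=\E\|Z\|_2^{2m}\int q_A^m\,d\sigma\geq k^m\int q_A^m\,d\sigma$. Now apply
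\eqref{eq:hyper}.

\subsection{From embeddings to measures}

The hypothesis that $p$ is not even enters only through the following classical formula.

\begin{lemma}\label{lem:fourier}
Let $p>0$, $p\notin2\mathbb N$. There exists $\kappa_p\neq0$ with the following property. Let
$\lambda$ be a finite signed measure on $\R$ with finite absolute moments of all orders, and
suppose that $\widehat\lambda(\xi):=\int\cos(\xi s)\,d\lambda(s)$ is $O(|\xi|^p)$ as $\xi\to0$.
Then
\[ \kappa_p\int|s|^p\,d\lambda(s)=\int_0^\infty\widehat\lambda(\xi)\,\frac{d\xi}{\xi^{1+p}}. \]
\end{lemma}

\begin{proof}
Let $2l<p<2l+2$ with $l$ an integer, and let $\rho(t)=\cos t-\sum_{j=0}^l(-1)^jt^{2j}/(2j)!$.
The function $\rho$ does not change sign, and it is $O(\min\{t^{2l},t^{2l+2}\})$. Hence
$\kappa_p:=\int_0^\infty\rho(t)t^{-1-p}\,dt$ converges absolutely and is not zero, and
$\int_0^\infty\rho(\xi s)\xi^{-1-p}\,d\xi=\kappa_p|s|^p$. The assumption gives
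$\int s^{2j}\,d\lambda=0$ for $0\leq j\leq l$, so the formula follows from Fubini's theorem.
\end{proof}

For $1\leq p<\infty$ define a finite measure on $(0,\infty)$ and a bounded smooth function by
\begin{align}\label{eq:omega}
d\omega_p(\xi):=e^{-\xi^2/2}\big(1-e^{-\xi^2/2}\big)^{\lceil p\rceil}\frac{d\xi}{\xi^{1+p}},
\qquad \varphi_p(s):=\int_0^\infty\cos(\xi s)\,d\omega_p(\xi).
\end{align}
The density of $\omega_p$ is positive, continuous and at most $e^{-\xi^2/2}$.

\begin{lemma}\label{lem:measure}
Let $1\leq p<\infty$, $p\notin2\mathbb N$, and $\eps\in(0,1)$. If $\ell_2^k$ $(1+\eps)$-embeds
into $\ell_p^n$, then there is a probability measure $\mu$ on $S^{k-1}$, supported on at most
$n$ points, such that $\nu:=\mu-\sigma$ satisfies, for all $x\in\R^k$,
\begin{align}
\left|\int|\ip{x}{u}|^p\,d\nu(u)\right|&\lesssim_p\eps\Lambda(x),\label{eq:H-p}\\
\left|\int\varphi_p(\ip{x}{u})\,d\nu(u)\right|&\lesssim_p\eps\Lambda(x).\label{eq:H-phi}
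\end{align}
\end{lemma}

\begin{proof}
Let $a_i$ be the non-zero rows of the embedding and $s=\sum_i\|a_i\|_2^p$. Let $\mu$ give mass
$\|a_i\|_2^p/s$ to $a_i/\|a_i\|_2$. For every unit vector $x$ the number
$\int|\ip{x}{u}|^p\,d\mu$ lies in $[1/s,(1+\eps)^p/s]$. So does its average over $x$, which
equals $b:=\int|\ip{e_1}{u}|^p\,d\sigma$. The two numbers therefore differ by at most
$((1+\eps)^p-1)b$. Since $b\lesssim_pk^{-p/2}$ by \eqref{eq:sphere} and H\"older's inequality,
\eqref{eq:H-p} follows by homogeneity.

Next, Lemma \ref{lem:fourier} gives
\[ \varphi_p(t)=\kappa_p\sum_{j=0}^{\lceil p\rceil}(-1)^j\binom{\lceil p\rceil}{j}
\E\big|t+\sqrt{j+1}\,g\big|^p. \]
For $t=\ip{x}{u}$ the expectation equals $\E|\ip{x+\sqrt{j+1}\,Z}{u}|^p$, because $u$ is a unit
vector. Thus \eqref{eq:H-phi} follows from \eqref{eq:H-p} and \eqref{eq:Lambda}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
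\section{Moment tensors of almost uniform measures}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $\omega$ is any non-zero finite positive measure on $(0,\infty)$ with finite
moments of all orders, and $\varphi(s)=\int\cos(\xi s)\,d\omega(\xi)$. We consider a Borel
probability measure $\mu$ on $S^{k-1}$ such that, for some $\eps>0$, the signed measure
$\nu=\mu-\sigma$ satisfies
\begin{align}\label{eq:H}
\left|\int\varphi(\ip{x}{u})\,d\nu(u)\right|\leq\eps\Lambda(x),\qquad x\in\R^k.
\end{align}
We fix an even integer $m\geq2$ and an integer $r\geq1$, and we set
\[ \eta:=\eps+k^{-m/2}. \]
\emph{Throughout the section, implicit constants depend only on $\omega$, $p$, $m$ and $r$.}
The nuclear norm estimate announced in the Introduction, written in dual form, is as follows.

\begin{theorem}\label{thm:tensor}
Assume \eqref{eq:H}. If $T$ is a tensor of order $2r$ with $\|T(v,\cdot)\|_{\HS}\leq1$ for all
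$v\in S^{k-1}$, then
\[ \left|\int\ip{T}{u^{\otimes2r}}\,d\nu(u)\right|\lesssim\eta. \]
\end{theorem}

Note that $\|T\|_{\HS}$ may be as large as $\sqrt k$. For the proof we introduce the functions
\[ \Phi(s,t):=\E\varphi(s+\sqrt t\,g)=\int\cos(\xi s)e^{-t\xi^2/2}\,d\omega(\xi),\qquad
\chi(s):=\partial_t\Phi(s,1),\qquad h(z):=\min\{|z|,1\}^m. \]
The function $\Phi$ and each of its derivatives are bounded on $\R\times[0,\infty)$.

Let $\mathcal B$ be the set of positive semidefinite $k\times k$ matrices $B$ with
$\|B\|_{\HS}\leq\sqrt k$. If $B\in\mathcal B$, then $\tr B\leq k$ and so $q_B\geq-1$. For
$0\leq t\leq1$ the matrix $Q=(1-t\tr B/k)I+tB$ is positive semidefinite, has trace $k$, and
satisfies $\ip{Qu}{u}=1+tq_B(u)$. Applying \eqref{eq:H} to $x=y+Q^{1/2}Z$, taking expectations
and using \eqref{eq:Lambda}, we obtain
\begin{align}\label{eq:cov}
\left|\int\Phi\big(\ip{y}{u},1+tq_B(u)\big)\,d\nu(u)\right|\lesssim\eps\Lambda(y),
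\qquad y\in\R^k,\ B\in\mathcal B,\ 0\leq t\leq1.
\end{align}
Our first step shows that quadratic forms are concentrated with respect to $\mu$.

\begin{lemma}\label{lem:conc}
For every $B\in\mathcal B$ we have $\int h(q_B)\,d(\mu+\sigma)\lesssim\eta$.
\end{lemma}

\begin{proof}
For $z\geq-1$ consider the $m$th finite difference
\[ D(z):=\sum_{j=0}^m(-1)^j\binom mj\Phi\Big(0,1+\frac{jz}{m}\Big)
=\int e^{-\xi^2/2}\big(1-e^{-z\xi^2/(2m)}\big)^m\,d\omega(\xi). \]
As $\partial_t^m\Phi$ is bounded, $D(z)\lesssim z^m$. On the other hand, for $b>0$,
\[ |1-e^{-zb}|\geq1-e^{-|z|b}\geq\min\{|z|,1\}(1-e^{-b}). \]
Since $m$ is even and $\omega$ is positive, this gives $D(z)\gtrsim h(z)$. By \eqref{eq:cov}
with $y=0$ we have $|\int D(q_B)\,d\nu|\lesssim\eps$. Therefore
\[ \int h(q_B)\,d(\mu+\sigma)\lesssim\int D(q_B)\,d\nu+2\int D(q_B)\,d\sigma
\lesssim\eps+\int q_B^m\,d\sigma\lesssim\eta, \]
where the last step is \eqref{eq:quad}.
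\end{proof}

This concentration allows us to differentiate \eqref{eq:cov} at $t=0$.

\begin{lemma}\label{lem:diff}
Let $A$ be a symmetric matrix with $\|A\|_{\HS}\leq\sqrt k$. Then:
\begin{itemize}
\item[\rm i.] $\displaystyle\int h(q_A)\,d(\mu+\sigma)\lesssim\eta$.
\item[\rm ii.] For every $y\in\R^k$,
$\displaystyle\left|\int\chi(\ip{y}{u})\,q_A(u)\,d\nu(u)\right|
\lesssim\eta\Lambda(y)+\int q_A^m\,d(\mu+\sigma)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $A=B-B'$, where $B$ and $B'$ are the positive and negative parts of $A$. Both belong to
$\mathcal B$, and $q_A=q_B-q_{B'}$. Since $h(z-z')\lesssim h(z)+h(z')$, assertion (i) follows
from Lemma \ref{lem:conc}.

For (ii), use Lagrange interpolation to choose $c_0,\ldots,c_{m-1}$, depending only on $m$,
such that $\sum_jc_jP(j/m)=P'(0)$ for all polynomials $P$ of degree less than $m$. Let
$\tau(z)=z\mathbf 1_{\{|z|\leq1\}}$. Then
\begin{align}\label{eq:fd}
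\Big|\sum_{j=0}^{m-1}c_j\Phi\Big(s,1+\frac{jz}{m}\Big)-\chi(s)\tau(z)\Big|\lesssim h(z),
\qquad s\in\R,\ z\geq-1.
\end{align}
For $|z|\leq1$ this is Taylor's formula for $t\mapsto\Phi(s,1+tz)$ on $[0,1]$, whose $m$th
derivative is $O(z^m)$. For $z>1$ it holds because $\Phi$ is bounded. Substitute
$s=\ip{y}{u}$ and $z=q_B(u)$ in \eqref{eq:fd} and integrate. By \eqref{eq:cov} and Lemma
\ref{lem:conc} we get
\[ \left|\int\chi(\ip{y}{u})\,\tau(q_B(u))\,d\nu(u)\right|\lesssim\eta\Lambda(y), \]
and the same holds for $B'$. Finally, for all real $z,z'$,
\[ \big|z-z'-\tau(z)+\tau(z')\big|\leq3\big(h(z)+h(z')\big)+(z-z')^m. \]
Indeed, the left-hand side vanishes if $|z|,|z'|\leq1$. Otherwise $h(z)+h(z')\geq1$, while the
left-hand side is at most $|z-z'|+2\leq3+(z-z')^m$. We apply this with $z=q_B(u)$ and
$z'=q_{B'}(u)$. As $\chi$ is bounded, another use of Lemma \ref{lem:conc} proves (ii).
\end{proof}

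For an individual matrix, the last term in (ii) is not controlled by the truncated moment in
(i). The next proposition rests on the observation that it is controlled on average, provided
that the matrix is a polynomial in a Gaussian vector.

\begin{proposition}\label{prop:random}
Let $A=A(Z)$ be a symmetric random matrix whose entries are polynomials in $Z$ of degree at most
$2r$. Assume that $\E\|A\|_{\HS}^2\leq k$ and that $\E\ip{Au}{u}^2\leq1$ for every
$u\in S^{k-1}$. Then
\[ \E\left|\int\chi(\ip{Z}{u})\,q_{A}(u)\,d\nu(u)\right|\lesssim\eta. \]
\end{proposition}

\begin{proof}
Let $L=1+\|A\|_{\HS}/\sqrt k$. By \eqref{eq:hyper}, applied to the polynomial $\|A\|_{\HS}^2/k$,
we have $\|L\|_{L_m}\lesssim1$. Lemma \ref{lem:diff} applies to every realization of $A/L$.

\smallskip
\noindent{\it Claim.} For every $u\in S^{k-1}$ we have $\E q_A(u)^m\lesssim\E h(q_{A/L}(u))$.

\smallskip
\noindent{\it Proof of Claim.} The random variable $X=q_A(u)$ is a polynomial in $Z$. Since
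$|\tr A|/k\leq\|A\|_{\HS}/\sqrt k$, we have $\|X\|_{L_2}\leq2$, and hence $\|X\|_{L_m}\lesssim1$
by \eqref{eq:hyper}. Moreover $|X|\leq\min\{|X|/L,1\}\,(L+|X|)$. Using \eqref{eq:hyper} again,
and then the Cauchy--Schwarz inequality, we find
\[ \|X\|_{L_m}\lesssim\|X\|_{L_{m/2}}\leq\big(\E h(X/L)\big)^{1/m}\,\big\|L+|X|\big\|_{L_m}
\lesssim\big(\E h(X/L)\big)^{1/m}. \]
This proves the Claim.

\smallskip
Integrating the Claim and using Lemma \ref{lem:diff}(i), we obtain
\begin{align}\label{eq:untrunc}
\E\int q_A^m\,d(\mu+\sigma)\lesssim\eta.
\end{align}
Now apply Lemma \ref{lem:diff}(ii) to $A/L$ and $y=Z$, and multiply by $L$:
\[ \left|\int\chi(\ip{Z}{u})\,q_A(u)\,d\nu(u)\right|
\lesssim\eta L\Lambda(Z)+L^{1-m}\int q_A^m\,d(\mu+\sigma). \]
Here $L\geq1$, and $\E L\Lambda(Z)\lesssim1$ by \eqref{eq:Lambda}. The result follows from
\eqref{eq:untrunc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tensor}]
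Let $d=2r-2$ and define a symmetric random matrix by
\[ A_{ij}:=\frac1{2\sqrt{d!}}\,\ip{T(e_i,e_j,\cdot)+T(e_j,e_i,\cdot)}{H_d(Z)}. \]
By \eqref{eq:hermite},
\[ \E\|A\|_{\HS}^2\leq\|T\|_{\HS}^2=\sum_{i=1}^k\|T(e_i,\cdot)\|_{\HS}^2\leq k,\qquad
\E\ip{Au}{u}^2\leq\|T(u,u,\cdot)\|_{\HS}^2\leq\|T(u,\cdot)\|_{\HS}^2\leq1, \]
so Proposition \ref{prop:random} applies. Let $S=k^{-1}\sum_iT(e_i,e_i,\cdot)$. Then
$\|S\|_{\HS}\leq1$ and $\sqrt{d!}\,q_A(u)=\ip{T(u,u,\cdot)-S}{H_d(Z)}$. The second relation in
\eqref{eq:hermite} gives $\E\chi(\ip{Z}{u})H_d(Z)=\E\chi^{(d)}(g)\,u^{\otimes d}$, whence
\[ \sqrt{d!}\;\E\big[\chi(\ip{Z}{u})\,q_A(u)\big]
=\E\chi^{(d)}(g)\,\Big(\ip{T}{u^{\otimes2r}}-\ip{S}{u^{\otimes d}}\Big). \]
Since $d$ is even, $|\E\chi^{(d)}(g)|=\frac12\int\xi^{d+2}e^{-\xi^2}\,d\omega(\xi)>0$. Integrating
with respect to $\nu$, we deduce from Proposition \ref{prop:random} that
\[ \left|\int\ip{T}{u^{\otimes2r}}\,d\nu\right|
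\lesssim\eta+\left\|\int u^{\otimes d}\,d\nu\right\|_{\HS}. \]
To bound the last term, let $f(x)=\int\varphi(\ip{x}{u})\,d\nu(u)$. Then
$\E\nabla^df(Z)=\E\varphi^{(d)}(g)\int u^{\otimes d}\,d\nu$, where
$|\E\varphi^{(d)}(g)|=\int\xi^de^{-\xi^2/2}\,d\omega(\xi)>0$. By \eqref{eq:bessel}, \eqref{eq:H}
and \eqref{eq:Lambda} we conclude that $\|\int u^{\otimes d}\,d\nu\|_{\HS}\lesssim\eps$.
\end{proof}

It remains to construct a tensor which distinguishes a measure of small support from $\sigma$.

\begin{theorem}\label{thm:support}
Assume \eqref{eq:H}. Suppose that the tensors $u^{\otimes r}$, with $u$ in the support of $\mu$,
span a space of dimension at most $n$, where $16r^rn\leq k^r$. Then
\[ \big(\eps+k^{-m/2}\big)\Big(1+\sqrt{n/k}\Big)\gtrsim1. \]
\end{theorem}

\begin{proof}
Let $R$ be the orthogonal projection of $(\R^k)^{\otimes r}$ onto this span. We regard it also
as the tensor of order $2r$ given by
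\[ R(x_1,\ldots,x_{2r})=\ip{R(x_1\otimes\cdots\otimes x_r)}{x_{r+1}\otimes\cdots\otimes x_{2r}}. \]
The non-negative quadratic form $v\mapsto\|R(v,\cdot)\|_{\HS}^2$ on $\R^k$ has trace
$\|R\|_{\HS}^2\leq n$. Hence at least half of its eigenvalues are at most $2n/k$. Let $P$ be the
orthogonal projection of $\R^k$ onto the span of the corresponding eigenvectors, and define $T$
by $T(v,\cdot)=R(Pv,\cdot)$. Then
\[ \tr P\geq k/2,\qquad \|T\|_{\HS}\leq\sqrt n,\qquad
\|T(v,\cdot)\|_{\HS}\leq\sqrt{2n/k}\quad(v\in S^{k-1}). \]

If $u$ is in the support of $\mu$, then $Ru^{\otimes r}=u^{\otimes r}$. As $R$ is self-adjoint,
\[ \ip{T}{u^{\otimes2r}}=\ip{Pu\otimes u^{\otimes(r-1)}}{u^{\otimes r}}=\ip{Pu}{u}. \]
Theorem \ref{thm:tensor}, applied to the tensor $P$ of order two, therefore yields
\[ \int\ip{T}{u^{\otimes2r}}\,d\mu=\int\ip{Pu}{u}\,d\mu\geq\frac{\tr P}{k}-C\eta\geq\frac12-C\eta. \]
On the other hand, by \eqref{eq:sphere},
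\[ \left\|\int u^{\otimes2r}\,d\sigma\right\|_{\HS}^2
=\iint\ip{u}{u'}^{2r}\,d\sigma(u)\,d\sigma(u')\leq(r/k)^r, \]
so that $|\int\ip{T}{u^{\otimes2r}}\,d\sigma|\leq\sqrt n\,(r/k)^{r/2}\leq1/4$. Applying Theorem
\ref{thm:tensor} to $\sqrt{k/(2n)}\,T$, we arrive at
\[ \frac14-C\eta\leq\int\ip{T}{u^{\otimes2r}}\,d\nu\leq C'\eta\sqrt{2n/k}, \]
which is the assertion.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lower bounds for embeddings of $\ell_2^k$ into $\ell_p^n$}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $1\leq p<\infty$, $p\notin2\mathbb N$ and $\eps\in(0,1)$. We assume that
$\ell_2^k$ $(1+\eps)$-embeds into $\ell_p^n$, so that $n\geq k$, and we take $\mu$ and $\nu$
from Lemma \ref{lem:measure}.

\begin{proof}[Proof of Theorem \ref{thm:main-1}]
Let $k^{-a}\leq\eps<1$. We have to show that $n\gtrsim_{p,a}k/\eps^2$, so we may assume that
$n\leq k/\eps^2\leq k^{2a+1}$. Put $m=2\lceil a\rceil$ and $r=m+2$. Then $k^{-m/2}\leq\eps$ and
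$n\leq k^{r-1}$. If $k<16r^r$, then $\eps\gtrsim_a1$ and the inequality $n\geq k$ suffices.
Otherwise $16r^rn\leq k^r$. By \eqref{eq:H-phi}, hypothesis \eqref{eq:H} holds with
$\omega=\omega_p$ and with $C_p\eps$ in place of $\eps$. Since $\mu$ is supported on at most $n$
points, Theorem \ref{thm:support} gives $\eps\sqrt{n/k}\gtrsim_{p,a}1$, as required.

For the second assertion let $k=k(\ell_p^n,\eps)$. We may assume that
$k>\eps^2n\geq n^\delta$. Then $k\geq2$ and $\eps\geq n^{-1/2}\geq k^{-1/(2\delta)}$, so the
first assertion applies with $a=1/(2\delta)$.
\end{proof}

We turn to Theorem \ref{thm:main-2}. From now on
\[ m:=\lceil\log(1/\eps)\rceil+\lceil p\rceil, \]
so that $m\geq p+1$, $e^{-(m-1)}\leq\eps$ and $m\lesssim_p\log(e/\eps)$. \emph{In the rest of
this section, implicit constants depend only on $p$.} We prove the following more precise
statement.

\begin{theorem}\label{thm:log}
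If $k\geq4m^2$, then
\[ n\gtrsim\frac{k^{p/2}}{\eps\,m^{p+1/2}}\qquad\text{and}\qquad
n\gtrsim\frac{k}{\eps^2\,m^{p+7}}. \]
\end{theorem}

Theorem \ref{thm:log} shows that either $k<4m^2$ or $k\lesssim m^{p+7}\psi(n,p,\eps)$. This is
the upper bound in Theorem \ref{thm:main-2}. The lower bound there follows from \eqref{eq:known}
and $k(\ell_p^n,\eps)\geq1$.

The proof uses finite differences of $|s|^p$ of logarithmic order, and polynomial approximation
to pass from a function to its derivative. Related devices are used for a different purpose in
\cite{LWW} and \cite{Li2}. We start with a tail estimate for the marginals of $\mu$.

\begin{lemma}\label{lem:tail}
For every $v\in\R^k$ with $\|v\|_2=\sqrt k/(2m)$,
\[ \int_{\{|\ip{v}{u}|\geq1\}}|\ip{v}{u}|^p\,d(\mu+\sigma)(u)\lesssim\eps\sqrt m. \]
\end{lemma}

\begin{proof}
Let $J$ be half the sum of $2m$ independent random signs, independent of $g$ and $Z$. Then $J$ is
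an integer, $|J|\leq m$, and $\E(-1)^Je^{iJ\theta}=\sin^{2m}(\theta/2)$. By Lemma
\ref{lem:fourier}, for every real $z$,
\[ \Delta(z):=\kappa_p\,\E(-1)^J|g+Jz|^p
=\int_0^\infty e^{-\xi^2/2}\sin^{2m}(\xi z/2)\,\frac{d\xi}{\xi^{1+p}}\geq0. \]
Using $|\sin t|\leq|t|$, $\xi^{2m-1-p}\leq1+\xi^{2m}$ and $\E g^{2m}\leq m^m$, we get
$\Delta(z)\lesssim(mz^2/4)^m$. Thus \eqref{eq:sphere} gives
\[ \int\Delta(\ip{v}{u})\,d\sigma(u)\lesssim\left(\frac{m^2\|v\|_2^2}{4k}\right)^m=16^{-m}\leq\eps. \]
Also $\Delta(\ip{v}{u})=\kappa_p\E(-1)^J|\ip{Z+Jv}{u}|^p$ and $\|Jv\|_2\leq\sqrt k$. By
\eqref{eq:H-p} and \eqref{eq:Lambda} we have $|\int\Delta(\ip{v}{u})\,d\nu|\lesssim\eps$, and
therefore $\int\Delta(\ip{v}{u})\,d(\mu+\sigma)\lesssim\eps$. Finally, if $|z|\geq1$, then
\[ \Delta(z)=|z|^p\int_0^\infty e^{-\theta^2/(2z^2)}\sin^{2m}(\theta/2)\,
\frac{d\theta}{\theta^{1+p}}\gtrsim\frac{|z|^p}{\sqrt m}, \]
as one sees by restricting the integral to $|\theta-\pi|\leq m^{-1/2}$. The lemma follows.
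\end{proof}

\begin{lemma}\label{lem:grad}
The function $f(y)=\int\varphi_p(\ip{y}{u})\,d\nu(u)$ satisfies
\[ \|\nabla f(y)\|_2\lesssim\frac{\eps\,m^{5/2}}{\sqrt k}\,\Lambda(y),\qquad y\in\R^k. \]
\end{lemma}

\begin{proof}
Fix $y$ and a vector $v$ with $\|v\|_2=\sqrt k/(2m)$, and let
\[ F(t)=\int_{\{|\ip{v}{u}|<1\}}\varphi_p(\ip{y+tv}{u})\,d\nu(u). \]
The functions $\varphi_p$ and $\varphi_p'$ are bounded and $p\geq1$. Hence \eqref{eq:H-phi} and
Lemma \ref{lem:tail} give
\[ \max_{|t|\leq1}|F(t)|\lesssim\eps\sqrt m\,\Lambda(y),\qquad
|F'(0)-\ip{\nabla f(y)}{v}|\lesssim\eps\sqrt m. \]
Moreover $|F^{(m)}|\leq2\int\xi^m\,d\omega_p\lesssim\E|g|^m\leq m^{m/2}$. So the Taylor
polynomial $P$ of $F$ at $0$, of degree at most $m-1$, satisfies
\[ \max_{|t|\leq1}|F(t)-P(t)|\lesssim\frac{m^{m/2}}{m!}\leq\Big(\frac e{\sqrt m}\Big)^m
\lesssim e^{-m}\leq\eps. \]
Bernstein's inequality for algebraic polynomials now yields
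\[ |F'(0)|=|P'(0)|\leq m\max_{|t|\leq1}|P(t)|\lesssim\eps m^{3/2}\Lambda(y). \]
Thus $|\ip{\nabla f(y)}{v}|\lesssim\eps m^{3/2}\Lambda(y)$, and we take the supremum over $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Some point $u_0$ has $\mu$-measure at least $1/n$. Since $\sqrt k/(2m)\geq1$, Lemma
\ref{lem:tail} with $v=\sqrt k\,u_0/(2m)$ gives $n^{-1}(\sqrt k/(2m))^p\lesssim\eps\sqrt m$. This
is the first estimate.

For the second, let $j=2m$ and $M=\int u^{\otimes j}\,d\nu$, and let $f$ be as in Lemma
\ref{lem:grad}. We have $\E(\nabla^jf)(\sqrt jZ)=\beta M$, where
\[ |\beta|=\big|\E\varphi_p^{(j)}(\sqrt j\,g)\big|
=\int\big(\xi e^{-\xi^2/2}\big)^j\,d\omega_p(\xi)\gtrsim j^{-1/2}e^{-j/2}. \]
For the last step we restricted the integral to $1\leq\xi\leq1+j^{-1/2}$ and used that
$\log\xi-\xi^2/2\geq-1/2-(\xi-1)^2$ for $\xi\geq1$. Apply \eqref{eq:bessel} with $d=j-1$ to each
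of the functions $x\mapsto(\partial_if)(\sqrt jx)$ and sum over $i$. We obtain
\[ j^{j-1}\beta^2\|M\|_{\HS}^2\leq(j-1)!\;\E\|(\nabla f)(\sqrt jZ)\|_2^2. \]
Since $(j-1)!\lesssim j^{j-1/2}e^{-j}$, Lemma \ref{lem:grad} and \eqref{eq:Lambda} imply
\[ \|M\|_{\HS}^2\lesssim j^{3/2}\,\frac{\eps^2m^5}{k}\,\E\Lambda(\sqrt jZ)^2
\lesssim\frac{\eps^2m^{p+7}}{k}. \]
On the other hand, keeping only the diagonal terms as in Welch's inequality \cite{We}, and using
\eqref{eq:sphere}, we find
\[ \|M\|_{\HS}^2=\iint\ip{u}{u'}^{2m}\,d\mu(u)\,d\mu(u')-\int\ip{e_1}{u}^{2m}\,d\sigma(u)
\geq\frac1n-\Big(\frac mk\Big)^m. \]
As $m\geq2$ and $k\geq4m^2$, we have $m/k\leq1/8<e^{-2}$, so
$(m/k)^m\leq(m/k)e^{-2(m-1)}\leq m\eps^2/k$. Hence $1/n\lesssim\eps^2m^{p+7}/k$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Further remarks}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent{\bf 1. The hypotheses, and what remains open.} For even $p$ the space $\ell_2^k$ embeds
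isometrically into $\ell_p^n$ with $n\leq\binom{k+p-1}{p}$ (see \cite{Ko}), so both of our main
theorems fail. The constant in Theorem \ref{thm:main-1} has to depend on $a$. Indeed, for fixed
$k$ one has $N(k,p,\eps)=o(\eps^{-2})$ as $\eps\to0$; see \cite{BL,Ma} for $p=1$ and \cite{Li1}
for general $p$. For $p>2$ not even, $k$ large and $k^{1-p/2}\leq\eps<1$, Theorem \ref{thm:log}
and \eqref{eq:known-N} give
\[ \frac{c_p\,k^{p/2}}{\eps\log^{p+1/2}(e/\eps)}\leq N(k,p,\eps)\leq\frac{C_p\,k^{p/2}}{\eps}. \]
We have not been able to close this gap.

\bigskip
\noindent{\bf 2. Approximation of the ball by zonotopes.} The support function of
$\sum_{i\leq n}[-a_i,a_i]$ is $\sum_{i\leq n}|\ip{a_i}{x}|$. Hence the case $p=1$ of Theorem
\ref{thm:main-1} and of \eqref{eq:known-N} can be stated as follows.

\begin{corollary}
Let $k\geq2$ and $k^{-a}\leq\eps<1$. The least number of origin-symmetric segments whose
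Minkowski sum $K$ satisfies $B_2^k\subseteq K\subseteq(1+\eps)B_2^k$ lies between
$c(a)k/\eps^2$ and $Ck/\eps^2$.
\end{corollary}

For example, a Minkowski average of $t$ rotations of the cube is a sum of $tk$ segments, so in
this range it is not within $1+\eps$ of a ball unless $t\geq c(a)/\eps^2$. Reis and Rothvoss
\cite{RR} have shown that $Ck/\eps^2$ segments suffice for every zonoid in $\R^k$ (see the account
in \cite{Li2}). The corollary shows that, for $\eps\geq k^{-a}$, this order is optimal and is
attained by the ball. In the same range, Theorem \ref{thm:main-1} removes the logarithmic factors
from the lower bound of \cite{Li2} for every $p\notin2\mathbb N$.

\bigskip
\noindent{\bf 3. Complex scalars.} Theorem \ref{thm:main-1} also holds for complex linear
embeddings between the complex spaces $\ell_2^k$ and $\ell_p^n$. For $z\in\mathbb C$ the number
$|z|^p$ is a fixed multiple of $\int_0^{2\pi}|\mathrm{Re}(e^{i\theta}z)|^p\,d\theta$. Thus the
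proof of Lemma \ref{lem:measure} produces a measure on $S^{2k-1}$ supported on at most $n$ great
circles. Each circle contributes at most $r+1$ to the dimension of the span of the tensors
$u^{\otimes r}$, and we apply Theorem \ref{thm:support} with $2k$ and $(r+1)n$ in place of $k$
and $n$.

\bigskip
\noindent{\bf 4. Spherical caps.} Let $\mathrm{disc}(\mu)$ be the supremum of
$|\mu(C)-\sigma(C)|$ over all spherical caps $C$. Caps have Vapnik--Chervonenkis dimension at
most $k+1$, so the empirical measure of $n$ independent uniform points has expected discrepancy
$O(\sqrt{k/n})$, see \cite{Ta}. When $n$ is polynomial in $k$, no choice of points and weights
improves on this order.

\begin{theorem}
Let $2\leq k\leq n\leq k^a$. Every probability measure $\mu$ on $S^{k-1}$ supported on at most
$n$ points satisfies $\mathrm{disc}(\mu)\geq c(a)\sqrt{k/n}$.
\end{theorem}

\begin{proof}
The function $\varphi(s)=e^{-s^2/2}$ has the form required in Section 3, and its total variation
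is $2$. Integration by parts gives \eqref{eq:H} with $\eps=2\,\mathrm{disc}(\mu)$ and $p=1$. Take
$m=2\lceil a\rceil$ and $r=\lceil a\rceil+1$. Then $k^{-m/2}\sqrt{n/k}\leq k^{-1/2}$, so Theorem
\ref{thm:support} gives the assertion once $k$ exceeds a constant depending on $a$. For the
remaining values of $k$, the number $n$ is bounded in terms of $a$, and small caps around the
heaviest atom show that $\mathrm{disc}(\mu)\geq1/n$.
\end{proof}

\end{document}
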